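\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\Zpb}{\overline{\mathbb{Z}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\mf}{\mathfrak}
\newcommand{\fm}{\mathfrak{m}}
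\newcommand{\fg}{\mathfrak{g}}
\newcommand{\br}{\bar{\rho}}
\newcommand{\brs}{\bar{\rho}^{\mathrm{ss}}}
\newcommand{\vpi}{\varpi}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gad}{G^{\mathrm{ad}}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\len}{length}

\title[Automorphy of reducible representations without self-duality]{Automorphy of reducible mod $p$ Galois representations over CM fields without self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a CM field. We ask which representations $\br\colon\Gamma_L\to\GL_n(\Fpb)$ are reductions of lattices in the Galois representations attached to conjugate self-dual cusp forms on $\GL_n$. Two conditions are necessary: the semisimplification of $\br$ must be automorphic, and $\br$ must have a filtration with conjugate self-dual graded pieces. In the ordinary case we prove that they are sufficient, under hypotheses on $p$ and under local conditions that always hold after a solvable base change. The representation $\br$ itself need not be self-dual in any sense. For example, if $p\nmid 2n$, $\zeta_p\notin L$, and the places above $p$ split in $L/L^+$, then every $n$-dimensional mod $p$ representation of the Galois group of the $p$-class field tower of $L$ is the reduction of a lattice in the Galois representation of a cusp form.
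\end{abstract}

\maketitle

\section{Introduction}

A $p$-adic Galois representation with reducible reduction has many stable lattices, and their reductions agree only up to semisimplification. Wiles asked whether Serre's conjecture survives for reducible representations if one keeps track of the lattice \cite[p.~445]{Wil}. For $\GL_2$ over $\Q$, nearly all cases were settled by Fakhruddin, Khare and Patrikis, who built on work of Hamblen and Ramakrishna \cite{HR}. We write $\kappa$ for the $p$-adic cyclotomic character.

\begin{thmalph}[Theorem 7.4 of \cite{FKP2}]
Let $p\geq3$, and let $\br\colon\Gamma_\Q\to\GL_2(\Fpb)$ be an extension of $1$ by an odd character different from $\bar\kappa^{-1}$. Then $\br$ is the reduction of a lattice in the Galois representation of a newform.
\end{thmalph}

They conjecture the same for odd representations valued in any $L$-group, and they prove lifting theorems for general reductive groups. Over number fields these do not give automorphy of non-semisimple representations beyond rank one \cite[\S9]{FKP2}. Moreover, oddness confines the method to representations with some self-duality. For $\GL_n$ over a CM field of degree $2d$, the space of regular de Rham deformations with fixed weights and determinant has expected dimension $-(n-1)d$, so one does not expect a general $\br$ to have such a lift at all.

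In this paper we study Wiles's question for $\GL_n$ over CM fields, for all $n$. It turns out that for reducible $\br$ self-duality is the wrong condition. The right one is much weaker.

\subsection{Automorphy of reducible representations over CM fields}
Let $L$ be an imaginary CM field with maximal totally real subfield $F$. Let $c\in\Gamma_F$ be a complex conjugation, and put $g^c=cgc$. A representation of $\Gamma_L$ is \emph{polarized} if it carries a non-degenerate symmetric form with $\langle g^cx,gy\rangle=\langle x,y\rangle$. A \emph{polarized filtration} is a $\Gamma_L$-stable filtration whose graded pieces are polarized.

Fix $n\ge2$, an isomorphism $\iota\colon\Qpb\cong\mathbb C$, and an algebraic character $\eta$ of $\Gamma_L$ with $\eta\eta^c=\kappa^{1-n}$. We call $\rho\colon\Gamma_L\to\GL_n(\Qpb)$ \emph{automorphic} if $\rho\otimes\eta\cong r_\iota(\pi)$ for a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb A_L)$. Such a $\rho$ is polarized \cite[Theorem 2.1.1]{BLGGT}. We call $\br\colon\Gamma_L\to\GL_n(\Fpb)$ \emph{automorphic} if it is isomorphic, without semisimplification, to the reduction of a stable lattice in an automorphic $\rho$ that is ordinary at $p$ and strongly irreducible (that is, irreducible on every open subgroup).

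The lattice need not be self-dual, so an automorphic $\br$ need not be polarized. It does have a polarized filtration, namely the Jantzen filtration of the lattice (Lemma \ref{lattice}). Our main theorem is a converse.

\begin{assumption}\label{ass}
The prime $p$ does not divide $2n$, every place of $F$ above $p$ splits in $L$, and $\zeta_p\notin L(\ad\br)$.
\end{assumption}

Call a finite place $w$ of $L$ \emph{bad} if either $w\nmid p$ and $p$ divides the order of $\br(I_w)$, or $w\mid p$ and $\br$ is ramified at $w$. We consider two local conditions on a filtered $\br$.
\begin{itemize}
\item[(L1)] For each bad $w$, the filtration splits over at least one of the two decomposition groups $\Gamma_w$ and $\Gamma_{w^c}$.
\item[(L2)] For each $w\mid p$, the restriction $\br|_{\Gamma_w}$ is triangularizable. Moreover it is unramified, or it is semisimple, or no two of its $n$ diagonal characters have ratio $\bar\kappa$.
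\end{itemize}

\begin{thmalph}[See Theorem \ref{main}]\label{B}
Let $\br\colon\Gamma_L\to\GL_n(\Fpb)$ satisfy Assumption \ref{ass}, and suppose that it has a polarized filtration for which (L1) and (L2) hold. If $\brs$ is automorphic, then so is $\br$.
\end{thmalph}

If $\br$ is itself polarized, then (L1) is empty for the one-step filtration, and the lattice we construct is self-dual. Under our hypotheses this reduces the conjecture of \cite{FKP2} for unitary groups, with automorphy understood on $\GL_n$ over $L$, to semisimple representations. In general, (L1) is a Selmer condition of Greenberg's type on the extension classes, and no global symmetry is required of them.

\begin{coralph}\label{C}
Let $\br$ satisfy Assumption \ref{ass}.
\begin{enumerate}
\item Suppose that $\br|_{\Gamma_w}$ is semisimple for each bad $w$. Then $\br$ is automorphic if and only if $\brs$ is automorphic and $\br$ has a polarized filtration.
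\item Suppose that $\brs$ is automorphic. Then $\br$ has a polarized filtration if and only if $\br|_{\Gamma_{LF'}}$ is automorphic for some solvable totally real extension $F'/F$ linearly disjoint from the Galois closure of $L(\br,\zeta_p)/F$.
\end{enumerate}
\end{coralph}

In the next result there is no automorphy hypothesis.

\begin{thmalph}[See \S\ref{characters}]\label{D}
Let $\bar\chi\colon\Gamma_L\to\Fpb^\times$ satisfy $\bar\chi^c=\bar\chi^{-1}$; the trivial character is allowed. Let $\br$ be upper triangular, with diagonal characters $1,\bar\chi,\dots,\bar\chi^{n-1}$ in any order. Suppose that Assumption \ref{ass} holds, and that (L1) and (L2) hold for the standard flag. Then $\br$ is automorphic.

In particular, under Assumption \ref{ass}, every everywhere unramified unipotent $\br$ is automorphic, and every unipotent $\br$ becomes automorphic over a solvable CM extension.
\end{thmalph}

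Example \ref{example} shows that the theorem applies to representations onto the full unitriangular group over any finite field, no twist of which is conjugate self-dual.

We do not treat $p\mid 2n$, and apart from Theorem \ref{D} we prove nothing about the automorphy of $\brs$. Nor do we claim that (L1) and (L2) are the weakest possible conditions. Some condition like (L1) is needed, however. Let $\br$ be an automorphic extension of one polarized character by another, and suppose that the two differ on $\Gamma_w$ for some $w\mid p$. Reducing the ordinary line in the lattice and in its dual shows that $\br$ splits at $w$ or at $w^c$.

\subsection{Lifting without self-duality}
As in \cite{HR} and \cite{FKP2}, we first lift $\br$ and then prove that the lift is automorphic. The first step needs no automorphic input.

\begin{thmalph}[See Theorem \ref{lifting}]
Let $\br$ satisfy Assumption \ref{ass} and have a polarized filtration satisfying (L1). Then $\br$ has a finitely ramified lift $\Gamma_L\to\GL_n(\Zpb)$ that is de Rham with regular Hodge--Tate weights and has Zariski-dense image in $\PGL_n$.
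\end{thmalph}

The idea is visible for $n=2$. Let $\chi_1,\chi_2$ be polarized characters, and suppose we have a polarized representation
\[
\begin{pmatrix}\chi_1&\epsilon b\\ \epsilon b'&\chi_2\end{pmatrix}+O(\epsilon^2).
\]
The polarization determines $b'$ from $b$, but it puts no symmetry on the cocycle $b$. Conjugating by $\diag(1,\epsilon)$ gives a lattice whose reduction is the extension defined by $b$. The deformation problem is polarized, so its expected dimension is zero, although $\br$ is not polarized.

\subsection{Comparison to earlier work}
Extension classes have long been extracted from congruences of the shape above, for instance by Hida and Tilouine \cite{HT}. Here we start from the class and construct the congruence. Over imaginary quadratic fields, Berger and Klosin \cite{BK} showed, under hypotheses on an Eisenstein ideal, that certain Selmer groups of characters have a basis of automorphic classes.

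Our lifts are constructed with the doubling method, which goes back to Neukirch \cite{Neu} and Khare--Larsen--Ramakrishna \cite{KLR}, and with the relative deformation theory of \cite{FKP1,FKP2}. See \cite{NP} for a recent extension of that theory to representations given modulo $p^n$. We need these methods for a non-reductive integral model and for residual representations with large centralizer, so we give full proofs.

The automorphy lifting theorems of \cite{Tho15,ANT} require the residual constituents to be distinct and conjugate self-dual, and those of \cite{SW,Pan,Tho26,DT} concern rank two. None of them covers our lifts, and we prove what we need as Theorem \ref{ALT}. Like \cite{Pan,NT,Tho26,DT}, we use Taylor--Wiles primes that are residually degenerate. Like Dotto and Thorne \cite{DT}, we propagate automorphy inside a patched deformation space. They use a connectedness theorem, whereas we construct an irreducible family joining the two representations directly, and move an eigenform along it with the Fitting ideal argument behind Wiles's numerical criterion. The level is changed by Taylor's method \cite{Tay08}.

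\subsection{A guide to the paper}
Sections \ref{prelim} and \ref{doublingsec} contain the Galois cohomology. Sections \ref{relsec} and \ref{liftsec} prove the lifting theorem. Sections \ref{familysec} and \ref{autsec} prove the automorphy lifting theorem and do not depend on \S\S\ref{relsec}--\ref{liftsec}. Section \ref{finalsec} combines the two.

\section{Preliminaries}\label{prelim}

Throughout, $p$ is odd and homomorphisms are continuous. We let $E\subset\Qpb$ be a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\vpi$, residue field $k$ and ramification index $e$. A representation of $\Gamma_w$, $w\mid p$, is \emph{ordinary} if it is upper triangular with de Rham diagonal characters whose labelled Hodge--Tate weights strictly increase ($\kappa$ has weight $-1$). It is then de Rham. Its weight is \emph{spaced} if consecutive labelled weights differ by at least $2$. In that case it is potentially crystalline, since no two Frobenius slopes differ by $1$. By local-global compatibility, $r_\iota(\pi)$ is ordinary if and only if $\pi$ is $\iota$-ordinary \cite[\S2]{Tho15}.

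\subsection{Polarizations and lattices}
Let $G=\GL_n\rtimes\{1,\jmath\}$, where $\jmath g\jmath^{-1}={}^tg^{-1}$, and let $\Gad=\PGL_n\rtimes\{1,\jmath\}$. For homomorphisms from $\Gamma_F$ to these groups we always require the preimage of the identity component to be $\Gamma_L$. If $r$ is $G$-valued, the image of any complex conjugation is $(x,\jmath)$ with $x$ symmetric. Hence $r|_{\Gamma_L}$ is polarized, and each complex conjugation has a fixed space of rank $n(n-1)/2$ on $\mf{sl}_n$. Conversely, a polarized representation written in an orthonormal basis extends to such an $r$ with $r(c)=\jmath$.

\begin{lemma}\label{lattice}
Let $\rho\colon\Gamma_L\to\GL_n(\Qpb)$ be polarized.
\begin{enumerate}
\item The reduction of any stable lattice has a polarized filtration.
\item A conjugate of $\rho$ extends to $r\colon\Gamma_F\to G(\Zpb)$ with $\bar r|_{\Gamma_L}$ semisimple. If a second polarized $\rho'$ has the same residual semisimplification, we can arrange that $\bar r'=\bar r$.
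\end{enumerate}
\end{lemma}

\begin{proof}
This is standard; compare \cite{Ser}. Choose an orthogonal basis $e_i$ of the lattice, and put $a_i=\langle e_i,e_i\rangle$. The dual lattice is stable too, so the matrix entries of $\rho$ satisfy $|g_{ij}|\le\min(1,|a_j/a_i|)$. Thus the reduction is block triangular, with one block for each value of $|a_i|$. In the orthonormal basis $e_i/\sqrt{a_i}$ the entries become $g_{ij}\sqrt{a_i/a_j}$. They are integral, and the reduction is now the direct sum of the same diagonal blocks. So these blocks are polarized, which proves (1).

Starting from a lattice with semisimple reduction \cite[Lemma 6.1]{FKP2}, we obtain the first claim of (2). Suppose that $\bar r'=x\bar rx^{-1}$ on $\Gamma_L$, both being written in orthonormal bases. Then $y={}^txx$ commutes with $\bar r(\Gamma_L)$. Let $z$ be a square root of $y$ that is a polynomial in $y$. The matrix $xz^{-1}$ is orthogonal and conjugates $\bar r$ to $\bar r'$, and it lifts to $\mathrm O_n(\Zpb)$.
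\end{proof}

\subsection{Obstructions}
Fix a semisimple polarized $\brs\colon\Gamma_L\to\GL_n(k)$, and put
\[
K_0=L(\ad\brs),\qquad K=L(\brs,\zeta_p),\qquad K_\infty=K(\mu_{p^\infty}),\qquad\Omega=K\cdot K_0(p),
\]
where $K_0(p)$ is the maximal pro-$p$ extension of $K_0$. These fields are Galois over $F$, the degree $[K:K_0]$ is prime to $p$, and $K_\infty\subset\Omega$. \emph{We assume that $\zeta_p\notin K_0$.} A finite $\Z_p[\Gamma_F]$-module $W$ is \emph{admissible} if $\Gamma_{K_0}$ acts on it through a $p$-group. We write $W^*=\Hom(W,\mu_{p^\infty})$.

\begin{lemma}\label{omega}
Let $W$ be admissible.
\begin{enumerate}
\item $H^0(\Gamma_F,W^*)=0$, and restriction $H^1(\Gamma_F,W^*)\to\Hom(\Gamma_\Omega,W^*)$ is injective.
\item Every $W$-valued cocycle vanishes on $\Gamma_\Omega$. If a homomorphism $r$ from $\Gamma_F$ to a finite group kills $\Gamma_\Omega$, then so does any lift of $r$ to an extension of that group by $W$.
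\end{enumerate}
\end{lemma}

\begin{proof}
The normal subgroup $\Gal(\Omega/K_0(p))$ of $\Gal(\Omega/F)$ has order prime to $p$ and acts on $W^*$ by a non-trivial character. So $H^i(\Gal(\Omega/F),W^*)=0$ for all $i$, which gives (1). For (2), note that $\Gamma_{K_0(p)}$ acts trivially on $W$ and has no non-trivial $p$-group quotient. Its image under a lift of $r$ is a central extension of a group of order prime to $p$ by a subgroup of $W$. This extension is a direct product, so that subgroup is trivial.
\end{proof}

Let $T$ be a finite set of places containing those above $p\infty$ and those where $W$ is ramified. (As $p$ is odd, we usually ignore the infinite places.) Let $D_T(W)$ be the Pontryagin dual of $H^1(\Gamma_{F,T},W^*)$. By the vanishing of $H^0$ in Lemma \ref{omega}, the functor $D_T$ preserves surjections of admissible modules. We use Poitou--Tate duality \cite[Chapter VIII]{NSW} in the following form. Given classes $z_v\in H^1(\Gamma_v,W)$, almost all unramified, there is a global class equal to $z_v$ for $v\in T$, and equal to $z_v$ up to an unramified class for $v\notin T$, if and only if
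\begin{equation}\label{PT}
\sum_v\langle z_v,\cdot\rangle_v=0\quad\text{in }D_T(W).
\end{equation}

An \emph{auxiliary prime} is a place $v\nmid p$ of $F$ that splits completely in $K$, with a choice of decomposition group $\Gamma_v$, of arithmetic Frobenius $\sigma_v$, and of an element $\tau_v$ generating the $p$-part of tame inertia. The maximal pro-$p$ quotient of $\Gamma_v$ has the single relation $\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{q_v}$, where $q_v$ is the norm of $v$. Fix an isomorphism $\mu_{p^\infty}\cong\Q_p/\Z_p$. If $\kappa(\sigma)\equiv1$ modulo the exponent of $W$ and $X\in W^\sigma$, define $\ell(\sigma,X)\in D_T(W)$ by $\psi\mapsto\langle X,\psi(\sigma)\rangle$. With $\tau_v$ suitably normalized, the explicit formula for the local pairing reads
\begin{equation}\label{pairing}
\langle z,\cdot\rangle_v=\ell(\sigma_v,z(\tau_v))
\end{equation}
for auxiliary $v\notin T$ with $q_v\equiv1$ modulo the exponent of $W$.

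\begin{lemma}\label{obstruction}
Let $\tilde H\to H$ be a surjection of finite groups with abelian kernel $W$, and let $r\colon\Gamma_F\to H$ make $W$ admissible. Suppose given lifts $\lambda_v\colon\Gamma_v\to\tilde H$ of $r|_{\Gamma_v}$ for all $v$, almost all unramified. Then $r$ lifts to $\tilde H$. There is a class $o(\lambda)\in D_T(W)$ that vanishes if and only if some lift is $W$-conjugate to $\lambda_v$ for $v\in T$ and differs from $\lambda_v$ by an unramified class for $v\notin T$. Multiplying $\lambda_v$ by a cocycle $z$ adds $\langle z,\cdot\rangle_v$ to $o(\lambda)$. If $W\subset W'$ is a larger admissible abelian normal subgroup of $\tilde H$, unramified outside $T$, then the class for $W'$ is the image of the class for $W$.
\end{lemma}

\begin{proof}
The obstruction to lifting lies in the everywhere locally trivial part of $H^2(\Gamma_F,W)$. This is dual to the locally trivial part of $H^1(\Gamma_F,W^*)$, which vanishes by Lemma \ref{omega} and Chebotarev's theorem. Let $\tilde r$ be a lift, write $\lambda_v=z_v\tilde r$, and put $o(\lambda)=\sum_v\langle z_v,\cdot\rangle_v$. All the assertions follow from \eqref{PT}.
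\end{proof}

When no $\lambda_v$ is specified at a place, $r$ will be unramified there and we take any unramified lift.

\section{The doubling method}\label{doublingsec}

\begin{prop}\label{doubling}
Let $\tilde H\to H$ be a surjection of finite groups whose kernel $W$ is an $\Fp$-vector space. Let $r\colon\Gamma_{F,T}\to H$ kill $\Gamma_\Omega$ and make $W$ admissible, and let $\lambda_v$ be lifts of $r|_{\Gamma_v}$ for $v\in T$. Suppose given:
\begin{itemize}
\item elements $X_1,\dots,X_s$ spanning $W$ over $\Fp$;
\item elements $\gamma_1,\dots,\gamma_s\in\Gamma_K$ acting trivially on $W$, and lifts $g_i\in\tilde H$ of $r(\gamma_i)$;
\item a finite Galois extension $\Omega_1/F$ inside $\Omega$.
\end{itemize}
Then there are $2s$ distinct auxiliary primes $v_i,v_i'\notin T$ and a lift $\tilde r$ of $r$, unramified outside $T$ and these primes, such that $\tilde r|_{\Gamma_v}$ is $W$-conjugate to $\lambda_v$ for $v\in T$, and such that for $v\in\{v_i,v_i'\}$ we have
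\[
\sigma_v|_{\Omega_1}=\gamma_i|_{\Omega_1},\qquad\tilde r(\sigma_v)=g_i,\qquad\tilde r(\tau_v)=X_i.
\]
\end{prop}

\begin{proof}
Let $\tilde r_0$ be any lift. By Lemma \ref{omega} we may enlarge $\Omega_1$ so that it contains $K$ and the field cut out by $\tilde r_0$. Enlarge $T$ to contain the places ramified in $\Omega_1$, taking $\lambda_v$ unramified at the new places. Write $\lambda_v=(2z_v)\tilde r_0$ for $v\in T$, and $g_i=y_i\tilde r_0(\gamma_i)$ with $y_i\in W$.

We construct, for $a=1,2,\dots$, disjoint $s$-tuples $(v_{a,i})_i$ of auxiliary primes outside $T$ and $W$-valued cocycles $h_a$. Write $\sigma_{a,i},\tau_{a,i}$ for the elements attached to $v_{a,i}$, and put $y_{a,i}=h_a(\sigma_{a,i})$. We require:
\begin{enumerate}
\item $\sigma_{a,i}$ and $\gamma_i$ agree on $\Omega_1$;
\item $h_a$ is unramified outside $T\cup\{v_{a,i}\}_i$, has the class of $z_v$ at each $v\in T$, and satisfies $h_a(\tau_{a,i})=X_i$;
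\item $h_a(\sigma_{b,i})=h_b(\sigma_{a,i})=y_i-y_{a,i}$ whenever $a<b$.
\end{enumerate}
Suppose this has been done for $a<b$, and let $T_b$ be the union of $T$ and the primes chosen so far. Conditions (2) and (3) prescribe the local classes of $h_b$ on $T_b$. Let $o\in D_{T_b}(W)$ be their contribution to the sum \eqref{PT}.

The homomorphism $(h_a)_{a<b}\colon\Gamma_{\Omega_1}\to W^{b-1}$ is surjective, as one sees by evaluating it on the $\tau_{a,i}$. So there are $\sigma_i\in\gamma_i\Gamma_{\Omega_1}$ with $h_a(\sigma_i)=y_i-y_{a,i}$ for all $a<b$. Multiplying $\sigma_i$ by $\delta_i\in\Gamma_\Omega$ preserves these properties and adds $\sum_i\ell(\delta_i,X_i)$ to $\sum_i\ell(\sigma_i,X_i)$. The homomorphism
\[
\Gamma_\Omega^s\to D_{T_b}(W),\qquad(\delta_i)\mapsto\sum_i\ell(\delta_i,X_i),
\]
is surjective: a class $\psi$ annihilated by its image vanishes on $\Gamma_\Omega$, because the $X_i$ span $W$, and so $\psi=0$. We can therefore arrange that $\sum_i\ell(\sigma_i,X_i)=-o$. Choose primes $v_{b,i}$ with $\sigma_{b,i}$ sufficiently close to $\sigma_i$. Then $h_b$ exists by \eqref{PT} and \eqref{pairing}.

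As $W$ is finite, there are $a<b$ with $y_{a,i}=y_{b,i}$ for all $i$. The cocycle $h=h_a+h_b$ takes the value $y_i$ at both $\sigma_{a,i}$ and $\sigma_{b,i}$, so $\tilde r=h\tilde r_0$ has the required properties.
\end{proof}

\section{Relative deformation theory for an order}\label{relsec}

In this section and the next, Assumption \ref{ass} is in force. Fix a decomposition $n=n_1+\dots+n_m$ and a non-zero $\epsilon\in\vpi\cO$. Writing matrices in blocks $x_{ij}$, put
\[
\cA=\{x\in M_n(\cO):x_{ij}\equiv0\bmod\epsilon^{|i-j|}\},\qquad\cJ=\epsilon\,(\cA\cap\epsilon M_n(\cO)).
\]
Then $\cA$ is an order and $\cJ$ is a two-sided ideal, and both are stable under transposition. Explicitly, $x\in\cJ$ if $x_{ii}\equiv0\bmod\epsilon^2$ and $x_{ij}\equiv0\bmod\epsilon^{|i-j|+1}$ for $i\ne j$. We have $\cJ=\epsilon^2\cO\oplus\cJ^0$, where $\cJ^0$ is the part of trace zero. The lattice $\cJ^0$ is spanned by nilpotent matrices of rank one, namely by multiples of the off-diagonal matrix units $E_{ll'}$ and by the matrices
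\[
\epsilon^2(E_{ll}+E_{l,l+1}-E_{l+1,l}-E_{l+1,l+1}).
\]
Put $G(\cA)=\cA^\times\rtimes\{1,\jmath\}\subset G(\cO)$. When we enlarge $E$, we keep $\epsilon$ fixed.

\begin{prop}\label{relative}
Let $\bar r\colon\Gamma_{F,S}\to G(\cA)/(1+\cJ)$ be a homomorphism whose image in $G(k)$ has semisimplification $\brs$ on $\Gamma_L$. Suppose that for each finite $v\in S$ there is a lift $\rho_v\colon\Gamma_v\to G(\cA)$ of $\bar r|_{\Gamma_v}$, de Rham with regular weights if $v\mid p$. Then, after enlarging $E$, there is a finitely ramified $r\colon\Gamma_F\to G(\cA)$ such that:
\begin{enumerate}
\item $r$ lifts $\bar r$ up to scalars in $1+\vpi\cO$;
\item the image of $r(\Gamma_L)$ in $\PGL_n(\cO)$ is open;
\item for $v\mid p$, $r|_{\Gamma_v}$ is de Rham with the same weights as $\rho_v$, and is ordinary if $\rho_v$ is.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 0: reductions.} There is a polarized algebraic character lifting $\det\brs$ and having the weights of $\det\rho_v$ at each $v\mid p$ \cite[Lemma A.2.5]{BLGGT}. As $p\nmid n$, lifts to $G(\cO)$ with this determinant correspond bijectively to lifts to $\Gad(\cO)$. So we work with $\Gad$, whose Lie algebra is $\fg=\mf{sl}_n(\cO)$. Put $\fg_M=\fg/\vpi^M$, and let $\cU_a$ be the kernel of $\Gad(\cO)\to\Gad(\cO/\vpi^a)$.

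For $v\in S$, let $R_v$ be an irreducible component through $\rho_v$ of the generic fibre of the local lifting ring with determinant $\det\rho_v$. At $v\mid p$ we use the potentially semistable ring, and an ordinary component if $\rho_v$ is ordinary \cite[Lemma B.4]{FKP2}. By \cite[Theorem 3.3.3]{BG}, $R_v$ is generically regular of dimension $d_v$, where $d_v=n^2-1$ for $v\nmid p$ and $d_v=n^2-1+[F_v:\Q_p]n(n-1)/2$ for $v\mid p$. After enlarging $E$, regular points accumulate at $\rho_v$ \cite[Lemma 4.9]{FKP1}, so we may assume that $\rho_v$ is a regular point. It suffices to find a $\Gad$-valued lift of $\bar r$ with open image that lies on $R_v$ for $v\mid p$. Indeed, its lift to $G$ is then the twist of a point of $R_v$ by a character of finite order on inertia.

Put $\alpha(Y)=Y_{11}-Y_{22}$, where the subscripts now denote matrix entries. We enlarge $k$ so that $\#k\ge n$ and so that, for all non-zero $Y,Y'\in\fg_1$, there is $g\in\GL_n(k)$ with
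\begin{equation}\label{general}
\alpha(g^{-1}Yg)\neq0,\qquad\tr(gE_{12}g^{-1}Y')\neq0.
\end{equation}
This is possible because $\fg_1$ is an irreducible representation of $\GL_n$, so that both expressions are non-zero functions of $g$, of degree bounded in terms of $n$.

\smallskip
\emph{Step 1: the first lifts.} Choose $b>e$ with $\vpi^bM_n(\cO)\subset\cJ$. Let $H_a=G(\cA)/\cO^\times(1+\vpi^a\cJ)$. The kernel of $H_{a+1}\to H_a$ is $\vpi^a\cJ^0/\vpi^{a+1}\cJ^0$. It is admissible and is spanned by classes of rank one nilpotent matrices $X_i$. We lift from $H_a$ to $H_{a+1}$ by Proposition \ref{doubling}, with these $X_i$, with $\gamma_i=1$ and $g_i=1$, and with $\Omega_1$ containing enough roots of unity.

At a new prime $v$ we need a local lift for the later steps. Let $\xi_i$ be the cocharacter of an $\mf{sl}_2$-triple through $X_i$, so that $\xi_i(t)$ scales $X_i$ by $t^2$. Define
\[
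\rho_v(\sigma_v)=\xi_i(q_v^{1/2}),\qquad\rho_v(\tau_v)=1+X_i,
\]
with $q_v^{1/2}\equiv1\bmod p$. This is a lift, since $q_v$ is as close to $1$ as we like. The eigenvalues of $\sigma_v$ on the centralizer of $X_i$ are non-negative powers of $q_v^{1/2}$, so $H^2(\Gamma_v,\fg\otimes E)=0$. Thus $\rho_v$ is a regular point of a component $R_v$ of dimension $n^2-1$. We add $v$ to $S$. After each step we replace the $\rho_v$ by conjugates that lift the new global representation.

After $b$ steps we obtain, by reduction, $r_b\colon\Gamma_F\to\Gad(\cO/\vpi^b)$. By the choice of $b$, every lift of $r_b$ to $\Gad(\cO)$ takes values in $G(\cA)/\cO^\times$ and lifts $\bar r$. From now on we use the filtration $\cU_a$, and we construct lifts $r_a$ modulo $\vpi^a$ by Proposition \ref{doubling}. At each step the new elements $\tau_v\in\Gamma_{K_\infty}$ generate the kernel. So $r_a(\Gamma_{K_\infty})\supset\cU_b/\cU_a$. Hence the image of $(r_a,\kappa)$ is $\Delta/\cU_a$, where $\Delta\subset\Gad(\cO)\times\Z_p^\times$ is the preimage of the image of $(r_b,\kappa)$.

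By Lazard's comparison with Lie algebra cohomology \cite[Chapter V]{Laz}, $H^1(\Delta,\fg\otimes E)=0$. The modules $H^i(\Delta,\fg)$ are finitely generated, so the length of $H^1(\Delta,\fg_M)$ is bounded independently of $M$. Fix $M$ with
\begin{equation}\label{lazard}
\len H^1(\Delta,\fg_M)<M.
\end{equation}
Fix a multiple $d\ge\max(b,M)$ of $e$ such that $1+p^{d/e}\in\kappa(\Gamma_K\cap\ker r_b)$. We continue as above, with rank one nilpotent $X_i$, until we reach $r_{d+M}$, adding the new primes to $S$. The set $S$ is now fixed.

\smallskip
\emph{Step 2: local conditions.} A \emph{local condition of level $N_0$} is a set $\cY_v$ of homomorphisms $\Gamma_v\to\Gad(\cO)$ lifting $r_M|_{\Gamma_v}$, together with a free $\cO/\vpi^M$-submodule $Z_v\subset Z^1(\Gamma_v,\fg_M)$ containing the coboundaries, with the following property. For $\lambda\in\cY_v$, $z\in Z_v$ and $a\ge N_0$, the homomorphism $(1+\vpi^az)\lambda\bmod\vpi^{a+M}$ is the reduction of a member of $\cY_v$.

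For $v\in S$, let $\cY_v$ consist of the points of $R_v$ congruent to $\rho_v$ modulo $\vpi^{N_0}$. Let $Z_v$ be the reduction of the saturated lattice of cocycles tangent to $R_v$ at $\rho_v$; it has rank $d_v$. This is a local condition for $N_0$ large \cite[Proposition 4.7]{FKP1}. Indeed, near $\rho_v$ the $E$-points of $R_v$ form the graph, over the tangent space, of an analytic function whose derivative vanishes at the origin. The required size of $N_0$ does not change when $\rho_v$ is conjugated. Fix $N_0\ge2d+M$ that works for all $v\in S$, and put $N=N_0+M$.

Call a diagonal matrix $t$ \emph{general} if $t=1+\vpi^dH$ with the entries of $H$ distinct modulo $\vpi$. For an auxiliary prime $v$ and $g_0\in\GL_n(\cO)$, let $\cY_v(g_0)$ consist of the homomorphisms
\[
\sigma_v\mapsto gtg^{-1},\qquad\tau_v\mapsto g(1+xE_{12})g^{-1},
\]
where $g\equiv g_0\bmod\vpi^M$, $t$ is general with $t_1/t_2=q_v$, and $x\in\vpi^{d+M}\cO$. Let $Z_v$ consist of the homomorphisms $z\colon\Gamma_v\to\fg_M$ with $\alpha(g_0^{-1}z(\sigma_v)g_0)=0$ and $z(\tau_v)\in\cO\cdot g_0E_{12}g_0^{-1}$. It has rank $n^2-1$, and we have a local condition of level $N_0$. To see this, take $g=1$ and write $z(\tau_v)=x'E_{12}$ and $z(\sigma_v)=D+[Y,H]$, with $D$ diagonal and $\alpha(D)=0$. Modulo $\vpi^{a+M}$, the homomorphism $(1+\vpi^az)\lambda$ is then the member with parameters
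\[
1+\vpi^{a-d}Y,\qquad(1+\vpi^aD)t,\qquad x+\vpi^ax'.
\]

Fix a general $t$ with $t_1/t_2=1+p^{d/e}$. By the choice of $d$, for each $a$ and $g$ there is $\gamma\in\Gamma_K$ with
\begin{equation}\label{gamma}
r_a(\gamma)=gtg^{-1},\qquad\kappa(\gamma)=t_1/t_2.
\end{equation}
For $d+M\le a<N$ we lift $r_a$ to $r_{a+1}$ by Proposition \ref{doubling}. We use spanning elements $X_i$ of the form $u\vpi^agE_{12}g^{-1}$ with $u\in\cO$, the corresponding elements \eqref{gamma}, and the lifts $gtg^{-1}$. We require $q_v\equiv t_1/t_2\bmod\vpi^N$. At each new prime, $r_{a+1}$ is then the reduction of a member of $\cY_v(g)$, which serves as the local lift in the later steps. We arrive at $r_N$, unramified outside a finite set $T\supset S$, and at local conditions $(\cY_v,Z_v)_{v\in T}$ such that each $r_N|_{\Gamma_v}$ is the reduction of a member of $\cY_v$.

\smallskip
\emph{Step 3: the Selmer group.} Let $\Sel\subset H^1(\Gamma_{F,T},\fg_M)$ be the Selmer group defined by the $Z_v$, and let $\Sel^*$ be the dual Selmer group. In the Greenberg--Wiles formula a finite place contributes $M(\operatorname{rank}Z_v-n^2+1)$ and a real place contributes $-Mn(n-1)/2$. These terms sum to zero, and $H^0(\Gamma_F,\fg_M^*)=0$. Hence $\len\Sel^*\le\len\Sel$. We claim that we can enlarge $T$, keeping $r_N$, so that
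\begin{equation}\label{killed}
\vpi^{M-1}\Sel^*=0.
\end{equation}

Suppose that $\psi\in\Sel^*$ and $\vpi^{M-1}\psi\ne0$. Identify $\fg_M^*$ with $\fg_M(1)$ by the trace form. By Lemma \ref{omega} there is $\delta'\in\Gamma_\Omega$ with $\psi(\delta')\not\equiv0\bmod\vpi$. Since $\len\Sel\ge M$, \eqref{lazard} shows that some $\phi\in\Sel$ is non-zero on $\ker(r_N,\kappa)$. This kernel lies in $\Gamma_{K_0}$ and $[K:K_0]$ is prime to $p$, so $\phi(\delta)\ne0$ for some $\delta\in\Gamma_K\cap\ker(r_N,\kappa)$. Apply \eqref{general} to the leading terms of $\phi(\delta)$ and $\psi(\delta')$ to obtain $g$, and let $\gamma$ be as in \eqref{gamma} with $a=N$. Multiply $\gamma$ by $\delta$ if necessary, and then by $\delta'$ if necessary; the second operation does not change $\phi(\gamma)$. We can thus assume that
\[
\alpha(g^{-1}\phi(\gamma)g)\ne0,\qquad\tr(gE_{12}g^{-1}\psi(\gamma))\in(\cO/\vpi^M)^\times.
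\]
Add to $T$ a prime $v$ with $\sigma_v$ close to $\gamma$, with the condition $\cY_v(g)$. A class in the new Selmer group is unramified at $v$, by global reciprocity against $\psi$ and \eqref{pairing}. So the new Selmer group is contained in the old one, and it does not contain $\phi$. The process therefore terminates, which proves \eqref{killed}.

\smallskip
\emph{Step 4: passage to the limit.} Let $a\ge N$. Suppose that $r_a\colon\Gamma_{F,T}\to\Gad(\cO/\vpi^a)$ lifts $r_{N_0}$ and is the reduction of some $\lambda_v\in\cY_v$ at each $v\in T$. Apply Lemma \ref{obstruction} to
\[
\Gad(\cO/\vpi^{a+1})\to\Gad(\cO/\vpi^{a+1-M}),
\]
whose kernel is $\fg_M$. Because $r_a$ exists, $o(\lambda)$ comes from $D_T(\vpi^{M-1}\fg_M)$. As $D_T$ preserves surjections, it lies in $\vpi^{M-1}D_T(\fg_M)$. By \eqref{killed} it annihilates $\Sel^*$, so it equals $\sum_{v\in T}\langle z_v,\cdot\rangle_v$ for some $z_v\in Z_v$. Replace $\lambda_v$ by a member of $\cY_v$ congruent to $(1-\vpi^{a+1-M}z_v)\lambda_v$ modulo $\vpi^{a+1}$. The obstruction now vanishes. We obtain $r_{a+1}\equiv r_a\bmod\vpi^{a+1-M}$, and it is locally the reduction of members of the $\cY_v$ because the $Z_v$ contain the coboundaries.

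The $r_a$ converge to a lift $r$ of $r_{N_0}$ that lies on $R_v$ for each $v\in S$. Its image contains $\cU_b$ modulo $\cU_{b+e}=\cU_b^p$, and hence contains $\cU_b$.
\end{proof}

\section{Deducing the lifting theorem}\label{liftsec}

\begin{thm}\label{lifting}
Let $\br\colon\Gamma_L\to\GL_n(\Fpb)$ satisfy Assumption \ref{ass} and have a polarized filtration satisfying (L1). Then $\br$ is the reduction of a lattice in a polarized, finitely ramified representation $\rho\colon\Gamma_L\to\GL_n(E)$ that is de Rham with regular weights and has open image in $\PGL_n(E)$. If (L2) holds, we can take $\rho$ ordinary of any spaced weight compatible with the polarization.
\end{thm}

\begin{proof}
Write $\br$ in block upper triangular form over $k$, using orthonormal bases of the $m$ graded pieces. Then $\br^*(g)={}^t\br(g^c)^{-1}$ is block lower triangular with the same diagonal blocks. Let $B$ be the $k$-algebra of pairs $(b^+,b^-)$ of a block upper and a block lower triangular matrix with the same diagonal blocks.

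Let $\cO_0$ be a sufficiently large coefficient ring with uniformizer $\vpi_0$. Put $\cO=\cO_0[\epsilon]$, where $\epsilon^h=\vpi_0$ and $h\ge2m$ is large, and put $\mathbf d=\diag(\epsilon^i1_{n_i})_i$. Send $(b^+,b^-)$ to the matrix with blocks $\epsilon^{j-i}b^+_{ij}$ for $i\le j$ and $\epsilon^{i-j}b^-_{ij}$ for $i\ge j$. This defines a ring homomorphism $B\to\cA/\cJ$, because $\vpi_0\cA\subset\cJ$ and because a product $x_{il}y_{lj}$ acquires an extra factor $\epsilon^2$ unless $l$ lies between $i$ and $j$. Transposition corresponds to $(b^+,b^-)\mapsto({}^tb^-,{}^tb^+)$. Hence $(\br,\br^*)$ extends to
\[
\bar r\colon\Gamma_F\to B^\times\rtimes\{1,\jmath\}\to G(\cA)/(1+\cJ),\qquad\bar r(c)=\jmath.
\]
If $r$ is as in Proposition \ref{relative}, then $\rho=\mathbf d\,r|_{\Gamma_L}\mathbf d^{-1}$ is integral and reduces to $\br$. So it remains to construct the local lifts $\rho_v$. We may conjugate $\bar r|_{\Gamma_v}$ by elements of $B^\times$, since these lift to $\cA^\times$.

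\emph{Case 1: $v\nmid p$, and no place above $v$ is bad.} The group $\bar r(I_v)$ has order prime to $p$. So $\Gamma_v/\ker(\bar r|_{I_v})$ has $p$-cohomological dimension $1$, and $\bar r|_{\Gamma_v}$ lifts across the pro-$p$ group $1+\cJ$.

\emph{Case 2: $v\mid p$, and no place above $v$ is bad.} Here $\bar r$ is unramified. The image of Frobenius is represented by a matrix over the polynomial ring $k[\epsilon]$, independent of $h$. After changing it modulo $\epsilon^{m+1}$, we may assume that its discriminant is non-zero, say of order $u$ in $\epsilon$. Lift its coefficients to $\cO_0$ to get $x\in\cA^\times$. For $h>u+m$, the spectral projectors $e_i$ of $x$ lie in $\epsilon^{-u}M_n(\Zpb)$. Choose de Rham characters $\psi_i\colon\Gamma_v\to1+\vpi_0\cO_0$ with the desired weights, by dividing crystalline characters by their Teichm\"uller parts. After we enlarge $E$, the homomorphism $\sum_i\psi_ie_i$ takes values in $1+\cJ$. Its product with the unramified representation defined by $x$ is an ordinary lift.

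\emph{Case 3: $v=ww^c$ is split, and $w$ or $w^c$ is bad.} By (L1) we can label the places so that the filtration splits at $w^c$. Take $\Gamma_v=\Gamma_w$. After conjugating by an element $(1,b^-)$, we may assume that $\br^*|_{\Gamma_w}$ is block diagonal. Let $\rho_w\colon\Gamma_w\to\GL_n(\cO_0)$ be any lift of $\br|_{\Gamma_w}$; it need not preserve the filtration. For $i>j$, the $(i,j)$ block of $\mathbf d^{-1}\rho_w\mathbf d$ is divisible by $\epsilon^{h-(i-j)}$, and so by $\epsilon^{i-j+1}$. Hence $\rho_v=\mathbf d^{-1}\rho_w\mathbf d$ takes values in $\cA^\times$ and lifts $\bar r|_{\Gamma_v}$.

For $w\nmid p$, a lift $\rho_w$ exists by \cite[Corollary 2.4.21]{CHT}. For $w\mid p$, there is a crystalline lift with regular weights by \cite[Theorem 6.4.4]{EG}. Under (L2) there is an ordinary lift of any weight. This is clear if $\br|_{\Gamma_w}$ is semisimple, and the argument of Case 2 with $m=1$ gives it if $\br|_{\Gamma_w}$ is unramified. In the remaining case, $H^2$ with coefficients in the strictly upper triangular matrices vanishes by local duality, so any lift of the diagonal characters extends to a triangular lift.

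\emph{Case 4: $v$ is not split, and the place $w$ above it is bad.} Then $v\nmid p$. The homomorphism $\bar r|_{\Gamma_v}$ differs from its block diagonal part by a cocycle with values in a $p$-group. By (L1) this cocycle is trivial on the subgroup $\Gamma_w$ of index $2$, so it is trivial by inflation-restriction and the Schur--Zassenhaus theorem. We may therefore assume that $\bar r|_{\Gamma_v}$ is block diagonal. Each block $\Gamma_v\to\GL_{n_i}(k)\rtimes\{1,\jmath\}$ lifts to $\cO_0$, since moduli spaces of Langlands parameters are flat over $\Z_p$ \cite[Theorem 4.1]{DHKM}.

Finally, note the order of the choices: we first choose $\cO_0$ so that the finitely many characters and local lifts above are defined over it, and then we choose $h$.
\end{proof}

\section{Lifting in families}\label{familysec}

Let $r_0,r_1\colon\Gamma_{F,S}\to G(\cO)$ have the same reduction $\bar r$, with $\bar r|_{\Gamma_L}=\brs$ as in \S\ref{prelim}. Assume that both are strongly irreducible on $\Gamma_L$ and de Rham with regular weights. We will join them by a family over an integral domain, to arbitrary precision, using a bounded number of auxiliary primes.

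\begin{lemma}\label{regular}
There is a finite set $\mathcal D\subset\Gamma_{K_\infty}$ such that, for $i=0,1$, the matrices $r_i(\delta)$ with $\delta\in\mathcal D$ are regular semisimple and congruent to $1$ modulo $p$, and the matrices $r_i(\delta)-1$ span $M_n(E)$.
\end{lemma}

\begin{proof}
The identity component $H_i$ of the Zariski closure of $r_i(\Gamma_L)$ acts irreducibly, and it contains a regular Hodge--Tate cocharacter. So its derived group acts irreducibly and contains regular semisimple matrices. Let $H$ be the identity component of the Zariski closure of $(r_0,r_1)(\Gamma_{K_\infty})$. As $K_\infty/K$ is abelian, the $i$th projection of $H$ contains the derived group of $H_i$. The elements of $(r_0,r_1)(\Gamma_{K_\infty})\cap H$ that are congruent to $1$ modulo $p$ and have both components regular are therefore Zariski-dense in $H$. The span of the matrices $x-1$, for $x$ in a projection of $H$, is a non-zero two-sided ideal of $M_n(E)$, so it is all of $M_n(E)$.
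\end{proof}

A \emph{local family from $r_0$ to $r_1$} consists of the following data:
\begin{itemize}
\item a complete Noetherian local $\cO$-domain $A_0$ with residue field $k$;
\item $\cO$-algebra maps $x_0,x_1\colon A_0\to\cO$, and $X\in A_0$ with $x_0(X)=0$ and $x_1(X)=\vpi$;
\item for each finite $v\in S$, a homomorphism $\lambda_v\colon\Gamma_v\to G(A_0)$ with $x_i\circ\lambda_v=r_i|_{\Gamma_v}$.
\end{itemize}
Put $I_0=\ker x_0\cap\ker x_1$. Then $A_0/I_0=\cO\times_k\cO$, and $(r_0,r_1)$ is a homomorphism $r_{01}\colon\Gamma_F\to G(A_0/I_0)$.

\begin{prop}\label{family}
Given a local family, there is a finite extension of domains $A\supset A_0$, with maximal ideal $\fm$ and residue field $k$, to which $x_0$ and $x_1$ extend, with the following property. For each large $M$ there are a set $Q_M$ of auxiliary primes outside $S$ and a homomorphism $\varrho_M\colon\Gamma_{F,S\cup Q_M}\to G(A/\fm^M)$ such that:
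\begin{enumerate}
\item $q_v\equiv1\bmod p^M$ for $v\in Q_M$. The size of $Q_M$, and the valuations of the discriminants of $r_0(\sigma_v)$ and $r_1(\sigma_v)$ for $v\in Q_M$, are bounded independently of $M$.
\item $x_i\circ\varrho_M\equiv r_i\bmod\vpi^M$, and $\varrho_M|_{\Gamma_v}$ is conjugate to $\lambda_v$ for $v\in S$.
\item With $I=I_0A$, the image of $\varrho_M$ modulo $\fm I+(\vpi)$ contains that of $1+M_n(I)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a_1,\dots,a_s$ generate $I_0$, and let $A$ be the quotient of $A_0[b_1,\dots,b_s]/(b_j^2-a_j)$ by a minimal prime. By lying over, each $x_i$ extends to $A$, with $x_i(b_j)=0$. Put $I'=(b_1,\dots,b_s)$, so that $I=(b_1^2,\dots,b_s^2)\subset I'$.

By Lemma \ref{regular} there is $C\ge1$ such that the $A_0/I_0$-span of the matrices $r_{01}(\delta)-1$, $\delta\in\mathcal D$, contains $\vpi^CM_n(A_0/I_0)$. The ideal $J=I+(\vpi^C)$ is open. Fix $N$ with $\fm^N\subset\fm J^2$. Let $\delta_0$ be a high $p$-power of an element of $\mathcal D$, so that $r_{01}(\delta_0)$ is the image of $1+\vpi^{2N}Y_0$ for some $Y_0\in M_n(A_0)$. Both $r_i(\delta_0)$ are still regular semisimple. None of these choices depends on $M$. From now on we work in $A/\fm^M$.

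\smallskip
\emph{Step 1: lifting modulo $\fm^NI'$.} Put $\mf a_j=\fm^jI+\fm^NI'$ for $0\le j\le N$. Modulo $\mf a_0$ we have the image of $r_{01}$. We lift it successively modulo the $\mf a_j$ by Proposition \ref{doubling}. We maintain a lift to $A/\fm^M$ of the restriction to each place of ramification. As the new inertia elements generate the kernel at each step, the group $\Gamma'$ generated by the $\tau_v$ introduced before stage $j$ maps onto $1+M_n(\mf a_0/\mf a_j)$. Note that $\Gamma'\subset\Gamma_{K_\infty}\cap\ker r_{01}$.

To pass from $\mf a_j$ to $\mf a_{j+1}$, choose finitely many pairs $(b,H)$, independently of $M$, with $b\in\{b_1,\dots,b_s\}$ and $H\in M_n(\fm^j)$, such that the $b^2H$ span $M_n(\mf a_j/\mf a_{j+1})$ over $\Fp$. For each pair put
\[
Y=bH+\vpi^NY_0,\qquad\Sigma=1+\vpi^NY,\qquad\Theta=1+bY.
\]
The matrices $\Sigma$ and $\Theta$ commute. Modulo $\fm^NI'$ we have $\Sigma\equiv1+\vpi^{2N}Y_0$ and $\Theta\equiv1+b^2H$. So some $\gamma\in\delta_0\Gamma'$ has image $\Sigma$ modulo $\mf a_j$. Apply Proposition \ref{doubling} with the triples $(X_i,\gamma_i,g_i)=(b^2H,\gamma,\Sigma)$ and with $\mu_{p^M}\subset\Omega_1$. At a new prime $v$ we have $r_i(\sigma_v)\equiv r_i(\delta_0)\bmod\vpi^M$. The group $1+M_n(\fm/\fm^M)$ is killed by $p^M$, and $q_v\equiv1\bmod p^M$. Hence $\sigma_v\mapsto\Sigma$, $\tau_v\mapsto\Theta$ is a local lift to $A/\fm^M$, as required.

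We obtain a lift $\varrho$ modulo $\fm^NI'$, unramified outside a set $T\supset S$ whose size does not depend on $M$, together with local lifts $\lambda_v$ to $A/\fm^M$ for $v\in T$.

\smallskip
\emph{Step 2: further primes.} Let $W_1=M_n(A/\fm J)$, with the adjoint action through $\varrho$. Let $\mathcal S$ be the set of $\sigma\in\Gamma_{K_\infty}$ with $r_{01}(\sigma)\in r_{01}(\mathcal D)$. It is stable under multiplication by $\Gamma'$ and by $\Gamma_\Omega$. Put $X_\sigma=\varrho(\sigma)-1\in W_1^\sigma$. The $A$-span of the $X_\sigma$, $\sigma\in\mathcal S$, contains the elements $\varrho(\sigma)(\varrho(\gamma')-1)$ for $\gamma'\in\Gamma'$, and so it contains $IW_1$. By the choice of $C$ it therefore contains $JW_1$.

We claim that the $A$-span of the elements $\ell(\sigma,X_\sigma)$, $\sigma\in\mathcal S$, contains $JD_T(W_1)$. Let $\psi\in H^1(\Gamma_{F,T},W_1^*)$ be annihilated by this span. Multiplying $\sigma$ by elements of $\Gamma_\Omega$, we see that $\psi(\Gamma_\Omega)$ annihilates every $AX_\sigma$, and hence $JW_1$. By Lemma \ref{omega}, $J\psi=0$. This proves the claim.

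By d\'evissage, the length of $D_T(W_1)$ is bounded in terms of $S$, $\#T$ and $\#W_1$. So a bounded number of elements $\sigma$ suffices. Choose a set $Q'$ of auxiliary primes outside $T$ whose Frobenius elements approximate them closely; in particular $q_v\equiv1\bmod p^M$ for $v\in Q'$. Put $Q_M=(T\setminus S)\cup Q'$. Then (1) holds.

\smallskip
\emph{Step 3: lifting modulo $\fm^M$.} Put $\mf c_j=\fm^{j+1}JI'$ and $\mf b_j=J\mf c_j$. Then
\[
\fm^NI'\subset\mf b_0,\qquad\mf c_0\mf c_j\subset\fm J\mf c_j=\mf b_{j+1}.
\]
We construct homomorphisms $\varrho^{(j)}\colon\Gamma_{F,T\cup Q'}\to G(A/\mf b_j)$, congruent to $\varrho$ modulo $\mf c_0$, with local lifts $\lambda_v$ to $A/\fm^M$. For $v\in T$ these will be conjugate to the lifts of Step 1. For $v\in Q'$ they will satisfy
\begin{equation}\label{filling}
\lambda_v(\tau_v)=1+c_v(\lambda_v(\sigma_v)-1)\quad\text{for some }c_v\in\mf c_0.
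\end{equation}
Any $\lambda_v(\sigma_v)\equiv1\bmod\fm$ and any $c_v$ define a homomorphism by \eqref{filling}. For $j=0$ take $\varrho$, and $c_v=0$.

Given $\varrho^{(j)}$, apply Lemma \ref{obstruction}, with the set $T$, to $G(A/\mf b_{j+1})\to G(A/\mf c_j)$. The kernel is $W=W_1\otimes_A\mf c_j/\mf b_{j+1}$. Because $\varrho^{(j)}$ exists, $o(\lambda)$ comes from $D_T(JW)$. As $D_T$ preserves surjections, $o(\lambda)$ lies in $JD_T(W)$, and $D_T(W)$ is the sum of the images of $D_T(W_1)$ under multiplication by elements of $\mf c_j$. By Step 2 there are therefore $c_v'\in\mf c_j$ with
\[
o(\lambda)=\sum_{v\in Q'}\ell(\sigma_v,c_v'X_{\sigma_v}).
\]
Replace $c_v$ by $c_v-c_v'$. By \eqref{pairing} the obstruction now vanishes, and we obtain $\varrho^{(j+1)}$. At $v\in Q'$ it agrees with $\lambda_v$ on $\tau_v$, and on $\sigma_v$ it agrees with $\lambda_v$ modulo $\mf c_j$. Change $\lambda_v(\sigma_v)$ to a lift of $\varrho^{(j+1)}(\sigma_v)$, keeping $c_v$. This alters the right side of \eqref{filling} only by an element of $M_n(\mf c_0\mf c_j)\subset M_n(\mf b_{j+1})$, so the induction continues.

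For $j$ large we obtain $\varrho_M$. It is congruent to $\varrho$ modulo $\mf c_0\subset I'\cap\fm J$, and $\fm J\subset\fm I+(\vpi)$. This gives (2) and (3).
\end{proof}

\section{Automorphy of the lifts}\label{autsec}

\begin{thm}\label{ALT}
Let $p$ be odd. Let $\rho\colon\Gamma_L\to\GL_n(\Qpb)$ be polarized, finitely ramified, strongly irreducible, and ordinary of spaced weight. If $\zeta_p\notin L(\ad\brs)$ and $\brs$ is automorphic, then $\rho$ is automorphic.
\end{thm}

By a \emph{base change} we mean the replacement of $F$ by a solvable totally real extension $F'$ linearly disjoint from $K$, and of $L$ by $LF'$. Such extensions exist with prescribed behaviour at finitely many places \cite[Lemma 4.1.2]{CHT}. Base change preserves the hypotheses, and it suffices to prove the conclusion afterwards \cite[Lemma 1.4]{BLGHT}. By Lemma \ref{lattice}, we extend all polarized lifts of $\brs$ that occur to $G$-valued lifts of one fixed $\bar r$.

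\subsection{Algebraic modular forms}\label{forms}
Assume that $L/F$ is unramified at the finite places, that $4\mid[F:\Q]$, and that $\eta$ is crystalline and unramified outside $p$. Let $S=S_p\sqcup R\sqcup\{v_a\}$ be a set of places split in $L$, where $S_p$ is the set of places above $p$. Assume that $\bar r$ is trivial at $S_p\cup R$ and unramified elsewhere, and that for $v\in R$ the number $q_v-1$ is divisible by a power of $p$ greater than $n$. The place $v_a$ is absolutely unramified of odd residue characteristic, its Frobenius is scalar under $\bar r$, and $q_{v_a}\not\equiv1\bmod p$. Such a place exists since $\zeta_p\notin K_0$, and every lift of $\bar r$ is unramified there.

A \emph{type} is a pair $(\lambda,\chi)$, where $\lambda$ is a weight and $\chi$ assigns to each $v\in R$ an $n$-tuple $\chi_v$ of characters of $k_v^\times$ of $p$-power order. Let $Q$ be a finite set of auxiliary primes outside $S$ with $q_v\equiv1\bmod p^M$. Put $\Delta_v=(k_v^\times\otimes\Z/p^M)^n$ and $\Delta_Q=\prod_{v\in Q}\Delta_v$.

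Consider $\cO$-valued algebraic modular forms of weight $\lambda$ on the definite unitary group in $n$ variables for $L/F$ that is quasi-split at all finite places. We take pro-$v$ Iwahori level at $v\in S_p$, Iwahori level with character $\chi_v$ at $v\in R$, and principal congruence level at $v_a$. At $v\in Q$ we take the kernel of the map from the Iwahori subgroup to $\Delta_v$, and elsewhere we take hyperspecial level. Let $\cM_Q(\lambda,\chi)$ be the ordinary part, localized at the maximal ideal of $\brs\otimes\bar\eta$. Let $\mathbb T$ be the algebra of endomorphisms generated by the unramified Hecke operators at split places. We twist all associated Galois representations by $\eta^{-1}$.

We use the following standard facts. See \cite[\S3.3]{CHT}, \cite[\S2]{Tay08} and \cite[\S2]{Ger} in general, \cite{Lab} for base change and descent, and \cite[\S2.2]{ACC} for (A3).
\begin{itemize}
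\item[(A1)] $\cM_Q(\lambda,\chi)$ is finite free over $\cO[\Delta_Q]$. Its $\Delta_Q$-coinvariants are identified, Hecke-equivariantly, with the forms of Iwahori level at $Q$.
\item[(A2)] $\mathbb T$ is reduced. Each $x\colon\mathbb T\to\Qpb$ has an associated semisimple representation $\rho_x\cong\rho_x^{c,\vee}$ of $\Gamma_{L,S\cup Q}$, compatible with the local Langlands correspondence. It is ordinary of weight $\lambda$, and at $p$ it is semistable over an extension independent of $x$ and $Q$. If $\rho_x$ is irreducible, it is automorphic. Conversely, every ordinary automorphic lift of $\brs$ of the given weight and level is some $\rho_x$.
\item[(A3)] For $v\in Q$ there are characters $t_{v,1},\dots,t_{v,n}$ of the Weil group at $v$, with values in Hecke operators at $v$, that commute with each other and with $\mathbb T$. The $t_{v,i}(\tau_v)$ form a basis of $\Delta_v$. On the eigenspace of $x$, the polynomial $\prod_i(Z-t_{v,i}(g))$ is the characteristic polynomial of $\rho_x(g)$. On the Iwahori invariants of an irreducible unramified principal series, the $t_{v,i}(\sigma_v)$ take the Frobenius eigenvalues in every order.
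\item[(A4)] As a module for $\Delta_Q$ and the unramified Hecke operators, $\cM_Q(\lambda,\chi)/\vpi$ is independent of the type $(\lambda,\chi)$.
\end{itemize}
A \emph{seed of type $(\lambda,\chi)$} is a lift $r_0$ of $\bar r$ whose restriction to $\Gamma_L$ is strongly irreducible and is a $\rho_x$ occurring in $\cM_\emptyset(\lambda,\chi)$.

We need two further results.
\begin{itemize}
\item[(NT)] If $r_0$ is a seed, then a class in $H^1(\Gamma_{F,S},\ad r_0\otimes E)$ that is de Rham at $p$ is zero.
\item[(Liu)] Let $V$ be a lattice in a representation of the Galois group of a $p$-adic field. If every $V/p^m$ is a subquotient of a lattice in a semistable representation with weights in a fixed interval, then $V[1/p]$ is semistable \cite[Theorem 1.0.2]{Liu}.
\end{itemize}
The first is \cite[Theorem A]{NT}. The image of $\Gamma_{L(\mu_{p^\infty})}$ is enormous in the sense of that paper, since the identity component of its Zariski closure is irreducible and contains regular semisimple elements. Moreover $H^1_g=H^1_f$ at each place, since the local components of a cusp form are generic \cite[\S1]{NT}.

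\subsection{Moving an eigenform along a family}\label{limit}
Let $r_0$ be a seed of type $(\lambda,\chi)$, let $r_1$ be as in \S\ref{familysec}, and suppose given a local family from $r_0$ to $r_1$. We assume that $E$ contains the eigenvalues of all matrices in $r_0(\Gamma_L)$ and $r_1(\Gamma_L)$, and the values of all eigensystems in $\cM_\emptyset(\lambda,\chi)$. Apply Proposition \ref{family}, and put $\cM_M=\cM_{Q_M}(\lambda,\chi)$. We freely pass to subsequences in $M$. In particular, $Q_M=\{v_{M,1},\dots,v_{M,l}\}$ with $l$ constant.

Let $\Pi_M$ be the Galois group over $F$ of the maximal pro-$p$ extension of $K$ unramified outside $S\cup Q_M$, and let $\Pi$ be the analogous group for $S$. The $\Pi_M$ have a bounded number of generators. So there are a free profinite group $\Phi$ of finite rank and surjections $\Phi\to\Pi_M$. Lift $\sigma_{v_{M,j}}$ and $\tau_{v_{M,j}}$ to $\sigma_{M,j},\tau_{M,j}\in\Phi$. By compactness we may assume that:
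\begin{itemize}
\item the composites $\theta_M\colon\Phi\to\Pi$ converge to a surjection $\theta$;
\item the $\varrho_M$ converge to $\varrho\colon\Phi\to G(A)$, so that $x_i\circ\varrho=r_i\circ\theta$;
\item the $\sigma_{M,j}$ and $\tau_{M,j}$ converge to elements $\sigma_j$ and $\tau_j$.
\end{itemize}
The matrices $\varrho(\sigma_j)$ and $\varrho(\tau_j)$ commute, $\theta(\tau_j)=1$, and $r_i(\theta\sigma_j)$ is regular semisimple. Adjoin to $A$ the joint eigenvalues $(a_{j,i},b_{j,i})_{1\le i\le n}$ of $\varrho(\sigma_j)$ and $\varrho(\tau_j)$. The result is again a local domain with residue field $k$ to which $x_0$ and $x_1$ extend, and we still call it $A$.

Let $\Phi_L\subset\Phi$ be the subgroup of index $2$ corresponding to $L$. Let $P$ be the universal deformation ring of the group determinant of $\brs\circ\theta$ on $\Phi_L$. It is Noetherian \cite[Proposition 3.7]{Che}. Put
\[
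\Lambda=\cO[[s_{j,i}]],\qquad P'=P[[u_{j,i},s_{j,i}]]\qquad(1\le j\le l,\ 1\le i\le n).
\]
The ring $P'$ acts on $\cM_M$. Here $P$ acts through the $\mathbb T$-valued determinant obtained by gluing the $\rho_x$, while $1+u_{j,i}$ and $1+s_{j,i}$ act as $t_{v,i}(\sigma_v)$ and $t_{v,i}(\tau_v)$ for $v=v_{M,j}$. There is also a homomorphism $\phi\colon P'\to A$, given by $\varrho$ on $P$, with $\phi(1+u_{j,i})=a_{j,i}$ and $\phi(1+s_{j,i})=b_{j,i}$.

Choose open ideals $\mf d_M\subset A$ tending to $0$ so slowly that, modulo $\mf d_M$, we have $\varrho_M=\varrho$, $\varrho(\sigma_{M,j})=\varrho(\sigma_j)$ and $\varrho(\tau_{M,j})=\varrho(\tau_j)$. Put
\[
\mf I_M=\operatorname{Ann}_{P'}(\cM_M)\cap\phi^{-1}(\mf d_M).
\]
We may assume that the $\mf I_M$ converge to an ideal $\mf I$, in the sense that $\mf I_M+\mf e=\mf I+\mf e$ for each open ideal $\mf e$ and all large $M$. Then $\phi(\mf I)=0$. We regard $\cO$ and its quotients as $P'$-modules through $x_0\circ\phi$.

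\begin{lemma}\label{unramified}
There is $m\ge1$ such that $\len\operatorname{Der}_\Lambda(P'/\mf I_M,\cO/\vpi^m)<m$ for all large $M$.
\end{lemma}

\begin{proof}
For fixed $m$, all derivations into $\cO/\vpi^m$ kill a common open ideal. So for $M$ large we may replace $\mf I_M$ by $\mf I$. It then suffices to show that the relative cotangent module of $P'/\mf I$ at $x_0\circ\phi$ has finite length, or equivalently that $\operatorname{Der}_\Lambda(P'/\mf I,\cO)=0$.

Let $y\colon P'/\mf I\to\cO[\varepsilon]$, with $\varepsilon^2=0$, lift $x_0\circ\phi$ and kill the $s_{j,i}$. The resulting trace function $t\colon\Phi_L\to\cO[\varepsilon]$ is the trace of a deformation $\tilde\rho\colon\Phi_L\to\GL_n(E[\varepsilon])$ of the absolutely irreducible $r_0\circ\theta$ \cite[Theorem 2.22]{Che}. Put
\[
N_m=\{h\in\Phi_L:t(hg)\equiv t(g)\bmod\vpi^m\text{ for all }g\in\Phi_L\}.
\]
These groups are open, and their intersection is $\ker\tilde\rho$. For fixed $m$ and large $M$, the map $y\bmod\vpi^m$ factors through
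\begin{equation}\label{embed}
P'/\mf I_M\subset\End(\cM_M)\times A/\mf d_M.
\end{equation}
So identities that hold in both factors for all large $M$ pass to $y$. We draw four consequences.

First, $t$ is conjugate self-dual. Hence $N_m$ is normal in $\Phi$. It contains $\ker(\Phi\to\Pi_M)$ for large $M$.

Second, $\tilde\rho(\tau_j)=1$. Indeed, the tame relation and the congruence $q_v\equiv1\bmod p^M$ show that $\sigma_j$ and $\tau_j$ commute modulo every $N_m$. By (A3) and the definition of $\phi$, for all $a\ge0$ we have
\[
t(\sigma_j^a\tau_j)=\sum_iy(1+u_{j,i})^a\,y(1+s_{j,i})=t(\sigma_j^a).
\]
So $\tilde\rho(\tau_j)-1$ lies in the centralizer of the regular semisimple matrix $\tilde\rho(\sigma_j)$, and is orthogonal to this centralizer under the trace form. It is therefore zero.

Third, $\tilde\rho$ factors through $\theta$. For large $M$ the group $N_m$ contains all $\tau_{M,j}$, and hence $\ker\theta_M$. Let $V$ be the intersection of the finitely many open subgroups of $\Pi$ of index $[\Phi:N_m]$. Then $N_m\supset\theta_M^{-1}(V)$, and $\theta_M\equiv\theta\bmod V$ for large $M$. So $\tilde\rho$ is a conjugate self-dual representation of $\Gamma_{L,S}$. Moreover, $t\bmod\vpi^m$ defines the same function on $\Gamma_L$ whether we use $\theta$ or $\theta_M$.

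Fourth, $\tilde\rho$ is de Rham. For a function $f$ on $\Gamma_L$, let $\langle f\rangle$ be the $\cO[\Gamma_L]$-module spanned by its translates. By \eqref{embed}, $\langle t\bmod\vpi^m\rangle$ is a subquotient of the direct sum of the modules $\langle\tr\rho_x\rangle$ and $\langle\tr\varrho_M\rangle$. For any representation $\rho'$, the module $\langle\tr\rho'\rangle$ is a quotient of $\cO[\rho'(\Gamma_L)]$, and so a subquotient of $\rho'^{\oplus n}$. In all our applications, $\lambda_v$ for $v\mid p$ is either constant or pulled back from a reduced $\cO$-flat crystalline lifting ring, \emph{and we assume this from now on}. Every Artinian quotient of such a ring is a subquotient of a finite product of rings of integers. So, over a fixed finite extension of $F_v$, all these modules are subquotients of lattices in semistable representations with bounded weights. The kernels of $\langle t\rangle\to\langle t\bmod\vpi^m\rangle$ are cofinal with the $\vpi^m\langle t\rangle$. By (Liu), $\langle t\rangle[1/p]$ is potentially semistable. It is isomorphic to $E[\tilde\rho(\Gamma_L)]$, so $\tilde\rho$ is potentially semistable as well.

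By (NT), $\tilde\rho$ is the trivial deformation, so $y=x_0\circ\phi$ on $P$. The $y(1+u_{j,i})$ are simple roots of the characteristic polynomial of $\tilde\rho(\sigma_j)$, so they are constant too.
\end{proof}

The ranks of the $\cM_M$ over $\cO[\Delta_{Q_M}]$ need not be bounded. The next proposition takes the place of the usual patching argument.

\begin{prop}\label{integral}
Let $\mf a\subset\Lambda$ be an ideal, and let $f_M\to f$ be a convergent sequence in $P'$. Suppose that $f_M\cM_M\subset\mf a\cM_M$ for infinitely many $M$. Then, for every homomorphism $y\colon A\to V$ to a discrete valuation ring, $y\phi(f)\in y\phi(\mf a)V$.
\end{prop}

\begin{proof}
Let $m$ be as in Lemma \ref{unramified}, and let $\mf q$ be the kernel of the map $A\to\cO/\vpi^m$ induced by $x_0$. Fix an open ideal $\mf d\subset\mf q$. Take one of the given $M$, large enough for what follows. In particular, $\mf d_M\subset\mf d$, $\phi(f_M)\equiv\phi(f)\bmod\mf d$, and $\Lambda\to A/\mf d$ factors through $\cO[\Delta_{Q_M}]$. By (A1), $\cM'=\cM_M\otimes_\Lambda A/\mf d$ is a free $A/\mf d$-module. The finite ring $B=P'/\mf I_M\otimes_\Lambda A/\mf d$ acts on it, and $\phi$ induces an augmentation $B\to A/\mf d$. Let $\mf n$ be its kernel.

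The Fitting ideal of the $B$-module $\mf n$ annihilates $\mf n$. Its image in $\cO/\vpi^m$ is the Fitting ideal of $\mf n\otimes_B\cO/\vpi^m$, a module dual to $\operatorname{Der}_\Lambda(P'/\mf I_M,\cO/\vpi^m)$. By Lemma \ref{unramified}, there is therefore $\beta\in B$ with $\beta\mf n=0$ and with non-zero image in $\cO/\vpi^m$.

By (A1) and (A3), the seed gives a $P'$-eigenvector $\xi_0\in\cM_M\otimes_\Lambda\cO$ that is not divisible by $\vpi$. For a suitable ordering of the Frobenius eigenvalues at $Q_M$, its eigencharacter is congruent to $x_0\circ\phi$ modulo $\vpi^m$. Lift $\xi_0$ to $\tilde\xi_0\in\cM_M$, and put $\xi=\beta(\tilde\xi_0\otimes1)\in\cM'$. Then $\xi\notin\mf q\cM'$, and $P'$ acts on $\xi$ through $\phi$. For every $j\ge1$ we get
\[
\phi(f)^j\xi=f_M^j\xi\in\mf a^j\cM'.
\]
A suitable coordinate of $\xi$ thus gives $z\in A\setminus\mf q$ with $z\phi(f)^j\in\phi(\mf a)^jA+\mf d$ for all $j$.

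As $A\setminus\mf q$ is compact, one $z$ works for all $\mf d$. So $z\ne0$ and $z\phi(f)^j\in\phi(\mf a)^jA$ for all $j$. Since $A$ is a Noetherian domain, $\phi(f)$ is integral over the ideal $\phi(\mf a)A$ \cite[Corollary 6.8.12]{HS}. Every ideal of $V$ is integrally closed, and the proposition follows.
\end{proof}

\begin{lemma}\label{minimal}
In the situation of \S\ref{limit}, $r_1|_{\Gamma_L}$ is automorphic.
\end{lemma}

\begin{proof}
Suppose not. For each of the finitely many eigensystems $x$ in $\cM_\emptyset(\lambda,\chi)$, choose $g_x\in\Phi_L$ with $\tr r_1(\theta g_x)\ne\tr\rho_x(\theta g_x)$. Let $t^{\mathrm{univ}}\colon\Phi_L\to P$ be the universal trace. Let $w_{M,j}\in P$ be the symmetric function $\prod_{i\ne i'}(\alpha_i-q_{v_{M,j}}\alpha_{i'})$ of the roots $\alpha_i$ of the universal characteristic polynomial of $\sigma_{M,j}$. Put
\[
f_M=\prod_x\bigl(t^{\mathrm{univ}}(g_x)-\tr\rho_x(\theta_Mg_x)\bigr)\prod_jw_{M,j}.
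\]
An eigenform of Iwahori level at $Q_M$ on which no $w_{M,j}$ vanishes is an irreducible unramified principal series at each place of $Q_M$, so its eigensystem is one of the $x$. As $\mathbb T$ is reduced, (A1) gives $f_M\cM_M\subset\mf a\cM_M$ for $\mf a=(s_{j,i})$. The $f_M$ converge to some $f$. We have $x_1\phi(f)\ne0$, because $q_{v_{M,j}}\to1$ and $r_1(\theta\sigma_j)$ is regular semisimple. But $x_1\phi(\mf a)=0$, which contradicts Proposition \ref{integral}.
\end{proof}

\subsection{Change of weight and level}

\begin{lemma}\label{change}
Suppose that there is a seed $r_0$ of type $(\lambda,\chi)$, and let $(\lambda',\chi')$ be any type. Then for some $Q$ there is an eigensystem $x$ in $\cM_Q(\lambda',\chi')$ such that $\rho_x$ is strongly irreducible and potentially unramified at $Q$.

Suppose in addition that each $\chi_v$ consists of distinct characters and that $\chi'=1$. Then, for any partitions $(\nu_v)_{v\in R}$ of $n$, we can require $\rho_x(\tau_v)$ to have Jordan type $\nu_v$ for all $v\in R$.
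\end{lemma}

\begin{proof}
We apply \S\ref{limit} with $r_1=r_0$. For the first assertion take $A_0=\cO[[X]]$ with constant $\lambda_v$, and let $y\colon A_0\to k[[z]]$ send $X$ to $z$. Put $Y_v=\emptyset$ for $v\in R$.

For the second assertion, let $R_v^\chi$ classify the lifts of the trivial representation of $\Gamma_v$ on which inertia has the characteristic polynomial prescribed by $\chi_v$. Its spectrum is geometrically irreducible, with generic point of characteristic zero (\cite[Proposition 3.1]{Tay08}; see also \cite[\S6.2]{ACC}). Let $A_0$ be the reduced quotient of $(\widehat\bigotimes_{v\in R}R_v^\chi)[[X]]$, which is a domain \cite[Lemma 3.3]{BLGHT}. Take $\lambda_v$ universal for $v\in R$ and constant otherwise. Let $N_v$ be a nilpotent matrix in Jordan form of type $\nu_v$. Let $\Theta_v=1+zN_v$, and let $\Sigma_v$ be the scalar $1+z^i$ on the $i$th Jordan block. These matrices commute and $\Theta_v^{q_v}=\Theta_v$, so they define a $k[[z]]$-point of $R_v^\chi$. With $X\mapsto z$ we obtain $y\colon A_0\to k[[z]]$.

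In this case let $Y_v\subset\GL_{n,\cO}^2$ be the Zariski closure of the characteristic zero pairs $(\Sigma,\Theta)$ such that $\Sigma\Theta\Sigma^{-1}=\Theta^{q_v}$ and $\Theta$ is unipotent of some type $\nu'\ne\nu_v$. We claim that the $k((z))$-point $(\Sigma_v,\Theta_v)$ does not lie in $Y_v$. Suppose that it lies in the closure of the pairs of type $\nu'$. Comparing the ranks of the powers of $\Theta-1$ gives $\nu_v\le\nu'$ in the dominance order. On that closure, the characteristic polynomial of $\Sigma$ has the form $\prod_i\prod_{j<\nu_i'}(Z-q_v^ja_i)$, since this is a closed condition. As $q_v=1$ in $k$, the partition $\nu_v$ is obtained by merging parts of $\nu'$, so $\nu_v\ge\nu'$. This contradiction proves the claim.

In both cases, extend $y$ to $y\colon A\to V$, where $V$ is the ring of integers of a finite extension of $k((z))$. The ideal $y(I)V$ is non-zero, as $X(X-\vpi)\in I$. Let $b\in y(I)$ generate it. By Proposition \ref{family}(3), for each $H\in M_n(k)$ there is $g\in\Phi_L$ with $y\varrho(g)\equiv1+bH\bmod b\fm_V$. If $H$ is idempotent, then $y\varrho(g)^{n!}-1$ is a non-zero multiple of a matrix congruent to $H$ modulo $\fm_V$. Idempotents span $M_n(k)$. So there are $g_1,\dots,g_{n^2}\in\Phi_L$ such that the matrices $y\varrho(g_i)^{n!}$ are linearly independent.

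For $v\in R$, lift $\sigma_v,\tau_v\in\Pi_M$ to $\Phi$; we may assume that these lifts converge. Together with the $g_i$ they form tuples $\mathbf g_M\to\mathbf g$ in $\Phi_L$. In the corresponding power of $\GL_{n,\cO}$, let $Y$ be the closed subset where either the $n!$th powers of the first $n^2$ matrices are dependent, or the pair indexed by some $v\in R$ lies in $Y_v$. It is stable under conjugation. The tuple $y\varrho(\mathbf g)$ is absolutely irreducible, so its orbit is closed, and it does not lie in $Y$. By \cite{Ses} there is an invariant function over $\cO$ that vanishes on $Y$ but not at this tuple. By \cite{Don} it is a polynomial in the coefficients of characteristic polynomials of words. Evaluating on $\mathbf g_M$ and $\mathbf g$, we obtain $f_M\to f$ in $P$ with $y\phi(f)\ne0$.

Let $w=\prod_j\prod_{i<i'}(s_{j,i}-s_{j,i'})\in\Lambda$. Suppose that $wf_M$ annihilates $\cM_{Q_M}(\lambda',\chi')$ for all $M$. The action of $P$ is determined by the unramified Hecke operators, so by (A4) $wf_M$ annihilates $\cM_M/\vpi$. This module is free over $k[[s_{j,i}]]/(s_{j,i}^{p^M})$, in which the annihilator of $w$ lies in degrees at least $p^M-\deg w$. So for each $h$ we have $f_M\cM_M\subset((\vpi)+\fm_\Lambda^h)\cM_M$ when $M$ is large. By Proposition \ref{integral}, $y\phi(f)\in\fm_V^h$ for all $h$, which is absurd.

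Hence for some $M$ there is an eigenform for $\mathbb T$ and $\Delta_{Q_M}$ in $\cM_{Q_M}(\lambda',\chi')\otimes\Qpb$, with eigensystem $x$, on which $wf_M\ne0$. As $w\ne0$, the eigenvalues of $\rho_x(\tau_v)$ for $v\in Q_M$ are distinct roots of unity, so $\rho_x$ is potentially unramified at $v$. As $f_M\ne0$, the Jordan types at $R$ are as required, and the $n!$th powers in the image of $\rho_x$ span $M_n(\Qpb)$. By regularity of the weights, the restriction of $\rho_x$ to an open normal subgroup is a sum of at most $n$ distinct irreducible representations. Every $n!$th power preserves each summand, so there is only one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ALT}]
Let $\lambda$ be the weight of $\rho$, and extend $\rho$ to $r_1$. After a base change we are in the setting of \S\ref{forms}, there is a seed of some type $(\lambda_0,1)$, and $r_1$ is unipotently ramified at $R$ and unramified outside $S$. Choose $\chi$ so that each $\chi_v$ consists of distinct characters.

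Apply the first part of Lemma \ref{change}, with target type $(\lambda,\chi)$. Then make a base change in which $S$ splits completely and which removes the ramification at $Q$. This gives a seed of type $(\lambda,\chi)$. In the same way, the second part gives a seed $r_0$ of type $(\lambda,1)$ such that $r_0(\tau_v)$ is conjugate to $r_1(\tau_v)$ for all $v\in R$. By Lemma \ref{minimal}, it remains to construct a local family from $r_0$ to $r_1$ after one more base change.

At $v\mid p$ we may assume that $r_0$ and $r_1$ are crystalline, since $\lambda$ is spaced. They are ordinary lifts of the trivial representation with the same weights. So they lie on a common geometrically irreducible component $R_v$ of the crystalline lifting ring (\cite[\S3.4]{Ger}, \cite[\S1.4]{BLGGT}). We take $A_0=(\widehat\bigotimes_{v\mid p}R_v)[[X]]$. At $v_a$ we use the unramified family that interpolates the two Frobenius matrices linearly in $X$.

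At $v\in R$, both representations factor through the two-dimensional $p$-adic Lie group generated by $\sigma_v$ and $\tau_v$. On its Lie algebra they are given by pairs $(U_i,N_i)$ with $[U_i,N_i]=\log(q_v)N_i$. After enlarging $E$ we have $N_1=gN_0g^{-1}$ with $g\in\mathrm{SL}_n(E)$. Writing $g$ as a product of elementary matrices, we find $g(X)\in\mathrm{SL}_n(E[X])$ with $g(0)=1$ and $g(\vpi)=g$. Conjugate the pair
\[
\bigl((1-X/\vpi)U_0+(X/\vpi)\,g^{-1}U_1g,\ N_0\bigr)
\]
by $g(X)$. This gives a Lie algebra representation over $E[X]$ with the given values at $X=0$ and $X=\vpi$. On a small enough lattice it takes values in $pM_n(\cO[X])$. So it exponentiates to a representation of an open subgroup of $\Gamma_v$ over $\cO[[X]]$ that joins $r_0$ to $r_1$. After a base change, this is the required $\lambda_v$.
\end{proof}

\section{The main theorems}\label{finalsec}

\subsection{Dependence on the semisimplification}

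\begin{thm}\label{main}
Let $\br\colon\Gamma_L\to\GL_n(\Fpb)$ satisfy Assumption \ref{ass} and have a polarized filtration for which (L1) and (L2) hold. Suppose that $\brs|_{\Gamma_{LF'}}$ is automorphic for some solvable totally real extension $F'/F$ linearly disjoint from $L(\brs,\zeta_p)$. Then $\br$ is automorphic.
\end{thm}

\begin{proof}
By Theorem \ref{lifting}, $\br$ is the reduction of a lattice in a polarized, strongly irreducible $\rho$ that is ordinary of spaced weight. By Theorem \ref{ALT}, $\rho|_{\Gamma_{LF'}}$ is automorphic. By solvable descent, so is $\rho$.
\end{proof}

Theorem \ref{B} is the case $F'=F$.

\begin{proof}[Proof of Corollary \ref{C}]
If $\br$ is automorphic, then Lemma \ref{lattice} shows that $\brs$ is automorphic and that $\br$ has a polarized filtration. Conversely, if $\brs$ is automorphic, then $\br$ is triangularizable at the places above $p$. Under the hypothesis of (1), conditions (L1) and (L2) hold for every filtration, and Theorem \ref{main} applies.

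In (2), a polarized filtration over $LF'$ is also one over $L$, by linear disjointness. In the other direction, choose $F'$ so that $\br$ becomes trivial at the places above $p$ and above the bad places, and apply (1) over $LF'$.
\end{proof}

\subsection{The case of characters}\label{characters}

\begin{proof}[Proof of Theorem \ref{D}]
The standard flag is a polarized filtration. By Theorem \ref{main}, it suffices to show that $1\oplus\bar\chi\oplus\dots\oplus\bar\chi^{n-1}$ is automorphic when $[F:\Q]$ is even.

The character $\bar\chi$ defines a dihedral projective representation of $\Gamma_F$. By Tate's theorem on lifting projective representations, $\bar\chi=\bar\psi/\bar\psi^c$ for some character $\bar\psi$. Since the places above $p$ split in $L/F$, we can lift $\bar\psi$ to an algebraic character $\psi$ whose infinity type is a $p$-ordinary CM type. Then $\Ind_L^F\psi$ comes from an ordinary Hilbert cusp form of parallel weight $2$. Its residual semisimplification is not a twist of $1\oplus\bar\kappa$, because $\zeta_p\notin L(\bar\chi)$.

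We raise the level by the argument of Ribet and Taylor \cite{Tay89}. Let $\mathcal S(U)$ be the space of $\cO$-valued forms of weight $2$ and sufficiently small level $U$ on the definite quaternion algebra over $F$ that is split at all finite places. Localize it at the maximal ideal of our form, including the operators $U_w$ for $w\mid p$. Choose $v$ outside the level, with $q_v\equiv1\bmod p$ and with trivial Frobenius in $\Ind_L^F\bar\psi$. Consider the degeneracy map $i\colon\mathcal S(U)^2\to\mathcal S(U_0(v))$ and the trace map $i^*$ in the other direction.

By strong approximation, the kernel of $i$ modulo $\vpi$ consists of forms that factor through the reduced norm. Their eigensystems belong to twists of $1\oplus\bar\kappa$, and by duality so do those of the cokernel of $i^*$. Hence, after localization, $i$ is injective with torsion-free cokernel and $i^*$ is surjective. The determinant $(q_v+1)^2-T_v^2S_v^{-1}$ of $i^*i$ is not a unit. So $i$ is not surjective, and there is an ordinary eigenform $f$, congruent to ours, that is Steinberg at $v$. It does not have complex multiplication, so the Zariski closure of the image of its Galois representation $\rho_f$ contains $\mathrm{SL}_2$.

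Write $\det\rho_f=\omega^2\det(\Ind_L^F\psi)$ with $\omega$ of $p$-power order, and put $\rho_2=\rho_f|_{\Gamma_L}\otimes(\psi^c\omega)^{-1}$. Its residual semisimplification is $1\oplus\bar\chi$. It is polarized by the form $(x,y)\mapsto\rho_f(c)x\wedge y$, which is symmetric because $\rho_f$ is odd. So $\Sym^{n-1}\rho_2$ is polarized, ordinary and strongly irreducible, and it has the required residual semisimplification. It is automorphic, since all symmetric powers of a Hilbert cusp form of regular weight without complex multiplication are automorphic \cite[Theorem A]{NTsym}.
\end{proof}

\begin{eg}\label{example}
Suppose that $p\nmid2n$, that $\zeta_p\notin L$, and that the places above $p$ split in $L/F$. Let $N$ be the upper unitriangular group in $\GL_n(k)$, and let $\jmath$ act on $N\times N$ by exchanging the factors. Starting from $\Gamma_F\to\{1,\jmath\}$, apply Proposition \ref{doubling} along a central series of $N$ with elementary abelian quotients. At the places above $p$ and those ramified in $L/F$, use the local lifts with values in $\{1,\jmath\}$. Take $\gamma_i=1$ and $g_i=1$, take each $X_i$ in one of the two factors, and require $q_v\equiv1\bmod\#N$. In later steps, lift the image of $\tau_v$ within the same factor.

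We obtain a surjection $\Gamma_F\to(N\times N)\rtimes\{1,\jmath\}$. Its first component $\br\colon\Gamma_L\to N$ is trivial above $p$, and it is trivial at $w^c$ whenever it is ramified at $w$. By Theorem \ref{D}, $\br$ is automorphic. But $\br$ and $\br^c$ cut out linearly disjoint extensions of $L$, so no twist of $\br$ is conjugate self-dual.
\end{eg}

\end{document}
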